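\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\pK}{K^{\Oh(1)}}
\newcommand{\sol}{\mathrm{sol}}

\title{Nearly Optimal Approximation of Long Cycles\\ in Bounded-Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How long a cycle can be found efficiently in an undirected graph whose longest cycle has length $L$? For graphs of bounded degree, the published algorithms find length $L^{c}$ for a fixed $c<1$, while the known hardness results exclude only subpolynomial approximation ratios. We nearly close this gap.

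For every $k$, we give a randomized algorithm that runs in time $2^{\Oh(k)}n^{\Oh(1)}$ on $n$-vertex graphs of bounded degree and finds a cycle of length $L^{1-\Oh(\log\log k/\log k)}$. In polynomial time this gives the ratio $n^{\Oh(\log\log\log n/\log\log n)}$. The ratio $n^{o(1/\log\log n)}$ is impossible unless 3-SAT has randomized $2^{\Oh(n^\delta)}$-time algorithms for all $\delta>0$. Under this assumption, the best polynomial-time ratio is therefore $n^{(\log\log n)^{-1+o(1)}}$. In time $2^{\Oh(n^\delta)}$ the same algorithm achieves a polylogarithmic ratio. The results extend to edge weights, to longest paths, and to longest closed trails in graphs of arbitrary degree.
\end{abstract}

\section{Introduction}

\textsc{Longest Cycle} and \textsc{Longest Path} are among the few classical optimization problems whose approximability is not known even roughly. Other questions depend on the answer. For example, Fomin, Golovach, Sagunov, and Simonov~\cite{FGSS} proved that any well-behaved guarantee $f(L)$ for the length of a cycle carries over to the part of the length that exceeds Dirac's bound. Their theorem treats $f$ as a black box, and they point out how far apart the known upper and lower bounds on $f$ are.

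The gap is wide already for graphs of bounded degree, where the known hardness results for undirected graphs hold. Karger, Motwani, and Ramkumar~\cite{KMR} excluded the ratios $2^{\log^{1-\varepsilon}n}$ and conjectured that some ratio $n^{\delta}$ is NP-hard to achieve. The published algorithms for bounded degree lose a polynomial factor. This leads to the following question.
\begin{quote}
What is the best approximation ratio for long paths and cycles in graphs of bounded degree, and how does it depend on the available time?
\end{quote}

\subparagraph{Our results.}
The main result is a trade-off between running time and approximation. Hidden constants depend only on the degree bound $\Delta$.

\begin{theorem}\label{thm:main}
For every fixed $\Delta$ there is a randomized algorithm with the following property. Its input is an integer $k\ge16$ and a graph of maximum degree at most $\Delta$ with nonnegative integer edge weights, whose heaviest cycle has weight $L\geq 1$. It runs in time $2^{\Oh(k)}$ times a polynomial in the input size, and with high probability it outputs a cycle of weight at least
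\[
L^{1-\Oh(\log\log k/\log k)}.
\]
\end{theorem}

The two most interesting choices are $k=\log n$ and $k=n^\delta$. Below, \textsc{Longest Circuit} asks for a longest closed trail, that is, a longest closed walk that repeats no edge.

\begin{corollary}\label{cor:main}
Consider \textsc{Longest Cycle}, \textsc{Longest Path} or \textsc{Longest $(s,t)$-Path} in graphs of bounded degree, or \textsc{Longest Circuit} in arbitrary graphs. Let $L$ be the optimum. With high probability one can find
\begin{enumerate}[label=(\alph*)]
\item a solution of length $\Omega\big(L^{1-\Oh(\log\log\log n/\log\log n)}\big)$ in polynomial time;
\item a solution of length $L/(\log n)^{\Oh(1/\delta)}$ in time $2^{\Oh(n^\delta)}$, for every fixed $0<\delta<1$.
\end{enumerate}
\end{corollary}

By (a), the conjecture of Karger, Motwani, and Ramkumar fails on graphs of bounded degree unless $\mathrm{NP}\subseteq\mathrm{BPP}$. By (b), not even a ratio $(\log n)^{\omega(1)}$ is NP-hard on these graphs, unless all of NP has randomized $2^{\Oh(n^\delta)}$-time algorithms for all $\delta>0$.

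The exponent of the ratio in (a) is optimal up to the factor $\log\log\log n$. This follows by choosing the parameters suitably in the self-improvement argument of~\cite{KMR}.

\begin{theorem}\label{thm:lower}
Suppose that for some $\delta_0>0$ no randomized algorithm solves 3-SAT in time $2^{\Oh(n^{\delta_0})}$. Then there is $\eta>0$ such that, on graphs of maximum degree three, no randomized algorithm approximates \textsc{Longest Path} or \textsc{Longest Cycle}
\begin{enumerate}[label=(\alph*)]
\item within $n^{\eta/\log\log n}$ in polynomial time, or
\item within $2^{\eta/\delta}$ in time $2^{\Oh(n^\delta)}$, for any fixed $0<\delta\le\eta$.
\end{enumerate}
\end{theorem}

The assumption is weaker than the randomized form of the Satisfiability Hypothesis. It is not affected by the recently reported refutations of the Exponential Time Hypothesis; see~\cite{SH}. Closed trails in graphs of maximum degree three are cycles, so Theorem~\ref{thm:lower} covers \textsc{Longest Circuit} too.

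For paths and cycles our proof needs the degree bound. We do not settle these two problems on graphs of unbounded degree.

\subparagraph{Related work.}
In general undirected graphs, Bj\"orklund and Husfeldt~\cite{BH} found paths of superlogarithmic length. The work of Gabow~\cite{Gabow} and of Gabow and Nie~\cite{GN} raised the guarantee to $2^{\Omega(\sqrt{\log L})}$. For maximum degree three, Feder, Motwani, and Subi~\cite{FMS} find a cycle of length about $L^{0.315}$. Chen, Gao, Yu, and Zang~\cite{CGYZ} find cycles of polynomial length in $3$-connected graphs of any bounded degree. These algorithms rest on lower bounds for the circumference of $3$-connected graphs. For cubic graphs the bound $\Omega(n^{0.8})$ is known~\cite{LYZ}, but its exponent cannot exceed $\log_98$~\cite{BS}. Hence such bounds alone cannot give a subpolynomial ratio.

Bazgan, Santha, and Tuza~\cite{BST} extended the hardness results of~\cite{KMR} to cubic Hamiltonian graphs. Directed graphs behave very differently: the ratio $n^{1-\varepsilon}$ is NP-hard even for bounded outdegree~\cite{BHK}, and Matsakis and Vesel\'y~\cite{MV} recently obtained a nearly optimal algorithm.

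We use two algorithmic tools: the unbreakable tree decompositions of Cygan et al.~\cite{lean}, and the algorithm of Bj\"orklund, Husfeldt, and Taslaman~\cite{BHT} for cycles through specified elements. Three of our steps have close predecessors. Ma and Zhao~\cite{MZ} merge disjoint cycles in vertex-transitive graphs in rounds that multiply the minimum length by $3/2$ at a small loss, and Lemma~\ref{lem:heavy} follows the same schedule. The first half of the proof of Lemma~\ref{lem:chain} is a variant of the theorem of Bondy and Locke~\cite{BL} that turns long paths into long cycles in $3$-connected graphs. Querying a subgraph with a matching that describes the outside of the solution is also used in the exact algorithm of~\cite{ELSX}.

\subparagraph{Paper structure.}
Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} fixes notation and quotes the results we use. Section~\ref{sec:bag} treats a single bag of the decomposition and contains most of the work. Section~\ref{sec:main} derives Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:lower}. Section~\ref{sec:concl} lists open questions.

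\section{Overview of the proofs}\label{sec:overview}

We run a dynamic program over a tree decomposition. Its adhesions have at most $K=\Theta(\log^3k)$ vertices, and its bags cannot be split by separators of that size. For each subtree, and each way in which the rest of a cycle can attach to it, we store one partial solution. A bag may be huge and may have many children, so we cannot combine the partial solutions optimally.

\subsection{One bag}

Suppose that some cycle collects weight at least $\tau$ from each of $m$ children of a bag. We show how to collect $\tau m^{1-\gamma}/\pK$, where $\gamma=\Theta(1/\log k)$. There are two steps.

First we ignore how the solution must attach to the rest of the graph. We cover many of the children by disjoint cycles and then merge these cycles. Unbreakability provides many disjoint paths between them. Among so many paths we can find a cyclic sequence in which consecutive paths end close together on a cycle, so switching along it loses little weight. A switch may split a heavy cycle, but it never creates a light one. In the end one heavy cycle remains.

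Then we restore the attachment. It is described by $p\le K$ virtual edges that the solution must contain, and they cut the solution into $p$ segments. A heavy cycle that is disjoint from the solution and joined to it by $p+1$ disjoint paths can be absorbed, because two of these paths end on the same segment. A few reroutings reduce the general case to this one. The only obstruction is a part of the graph cut off from the virtual edges by at most $p$ vertices. There are few such parts. Inside each of them at most $p/2$ virtual edges are needed, so we can recurse.

\subsection{The whole tree}

We cannot afford the loss $\pK$ at each of many nested bags. To limit it, we also show that the contributions of up to $k$ children can be combined without loss. Either few children are heavy and we try all choices, or many are heavy and the procedure above already returns enough. As a result, the factor $\pK$ is paid only once each time the weight grows by a factor of $k$. The factors $m^{\gamma}$ amount to $L^{\Oh(\gamma)}$ in total.

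\section{Preliminaries}\label{sec:prelim}

Input graphs are finite, simple and undirected, and logarithms are binary. We identify a set of edges with the subgraph it forms. For a vertex set $U$ of a graph $H$, the set of neighbors of $U$ outside $U$ is $N_H(U)$, and $N_H[U]=U\cup N_H(U)$. Disjoint paths or cycles are vertex-disjoint. An $A$--$A'$ path starts in $A$, ends in $A'$, and has no inner vertex in $A\cup A'$. The weight of a subgraph is the total weight of its edges.

Consider a rooted tree decomposition with bags $B_t$. The \emph{adhesion} $\sigma(t)$ is the intersection of $B_t$ with the bag of the parent of $t$, and it is empty at the root. Let $\alpha(t)$ be the union of the bags in the subtree of $t$, minus $\sigma(t)$.

\begin{proposition}[Cygan et al.~\cite{lean}]\label{prop:lean}
Given a graph $G$ and an integer $K$, one can compute in time $2^{\Oh(K\log K)}n^{\Oh(1)}$ a rooted tree decomposition with the following properties. Every adhesion has size at most $K$. For every non-root node $t$, the graph $G[\alpha(t)]$ is connected and $N_G(\alpha(t))=\sigma(t)$. For every bag $B$, every $1\le i\le K$ and every separation $(A,A')$ of $G$ of order at most $i$, we have $|A\cap B|\le i$ or $|A'\cap B|\le i$.
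\end{proposition}

We use the last property in the following form.
\begin{enumerate}[label=(U)]
\item\label{U} If $1\le i\le K$ and each of two vertex sets contains more than $i$ vertices of the same bag, then no set of at most $i$ vertices meets all paths of $G$ between them.
\end{enumerate}

\begin{proposition}[Bj\"orklund, Husfeldt, and Taslaman~\cite{BHT}]\label{prop:bht}
A cycle through $r$ specified vertices or edges can be found, if one exists, with high probability in time $2^rn^{\Oh(1)}$.
\end{proposition}

This is our only use of randomness. By repetition we may assume that all calls succeed.

\begin{proposition}[Mader~\cite{Mader}, Lov\'asz~\cite{Lovasz}]\label{prop:mader}
Let $\mathcal S$ be a family of disjoint vertex sets. An $\mathcal S$-path joins two different members of $\mathcal S$ and has no inner vertex in any member. A maximum family of disjoint $\mathcal S$-paths can be found in polynomial time. If it has $\nu$ paths, then some set of at most $2\nu$ vertices meets all $\mathcal S$-paths.
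\end{proposition}

\begin{proposition}[important separators~\cite{Marx,CLL}]\label{prop:imp}
Given vertices $v,z$ and an integer $p$, one can list in time $4^pn^{\Oh(1)}$ a family of $v$--$z$ vertex separators of size at most $p$ with the following property. For every $v$--$z$ separator $Z$ of size at most $p$ there is a listed $Z'$ such that the component of $v$ after deleting $Z'$ contains its component after deleting $Z$.
\end{proposition}

\subparagraph{Parameters.}
Let $G$ be connected and of maximum degree at most $\Delta$, where $\Delta\geq3$, and let $w$ be its weight function. For an integer $k\ge4$ put
\[
\varepsilon=\frac1{\log k},\qquad \gamma=\frac\varepsilon4,\qquad a=\Big\lceil\frac{12}\gamma\Big\rceil,\qquad K=12(\Delta+1)a^3 .
\]
Fix the decomposition given by Proposition~\ref{prop:lean} for this $K$. Let $G_t$ be the set of edges with an end in $\alpha(t)$. The \emph{pieces at $t$} are the sets $G_u$ for the children $u$ of $t$, together with the remaining edges of $G_t$, each taken singly. Pieces are connected. The pieces at $t$ and the set $E(G)\setminus G_t$ partition $E(G)$. Each of these parts has at most $K$ vertices in $B_t$, and different parts share only vertices of $B_t$.

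\subparagraph{Patterns.}
For an edge set $X$, let $\partial X$ be the set of vertices incident both with an edge in $X$ and with an edge outside $X$. A \emph{pattern} on $X$ is a pair $\pi=(F,I)$. Here $F$ is a set of disjoint pairs from $\partial X$, viewed as \emph{virtual edges} of weight zero, and $I\subseteq\partial X\setminus V(F)$. We require $I=\emptyset$ if $F=\emptyset$. A \emph{solution} of $\pi$ is a cycle of the multigraph $(X-I)+F$ that contains $F$; two parallel edges count as a cycle. The non-virtual edges of a solution form its \emph{linkage}. If $F\neq\emptyset$, the linkage consists of $|F|$ disjoint paths, called the \emph{segments}.

A cycle $C$ with an edge in $X$ determines a pattern on $X$. The edges of $C$ outside $X$ form disjoint paths. The pairs of ends of these paths form $F$, and their inner vertices in $\partial X$ form $I$. We often use the following \emph{substitution}: replacing $C\cap X$ by the linkage of any solution of this pattern gives a cycle, which agrees with $C$ outside $X$.

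Given $r$ disjoint paths in $X-I$, we can \emph{complete} them to a solution of $\pi$, if this is possible, in time $2^{r+|F|}n^{\Oh(1)}$. Replace each of these paths and each virtual edge by a path of length two with a new middle vertex, and apply Proposition~\ref{prop:bht} to the middle vertices.

\section{Collecting weight at one bag}\label{sec:bag}

In this section we fix a node $t$ and write $B=B_t$. All pieces are pieces at $t$. The aim is the following lemma.

\begin{lemma}\label{lem:bag}
Let $X=G_t$, or $X=G_t\setminus G_u$ for a child $u$ of $t$. Suppose that every piece contained in $X$ comes with a list of $2^{\Oh(K\log K)}$ linkages. Let $\pi$ be a pattern on $X$ that has a solution. In time $2^{\Oh(kK\log K)}$ times a polynomial, one can find a solution $Q$ of $\pi$ with the following property.

Let $C$ be any cycle of $G$ with pattern $\pi$ on $X$, and let $\tau>0$. Let $\mathcal A$ be the set of pieces $D\subseteq X$ for which $C\cap D$ is a listed linkage of weight at least $\tau$. Then
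\begin{enumerate}[label=(\roman*)]
\item $w(Q)\ge\tau|\mathcal A|^{1-\gamma}/\pK$;
\item $w(Q)\ge\min\big\{2k\tau,\ \sum_{D\in\mathcal A'}w(C\cap D)\big\}$ for every $\mathcal A'\subseteq\mathcal A$ with $|\mathcal A'|\le k$.
\end{enumerate}
\end{lemma}

\subsection{A cycle through many pieces}

Fix an integer $c=c(\Delta)$ such that
\begin{equation}\label{eq:c}
c\,(3/2)^j>12(\Delta+1)\big(12(j+1)^2\big)^3\qquad\text{for all }j\ge0 .
\end{equation}
The \emph{ball} of a piece $D$ is the set of vertices that can be reached from $V(D)$ by a path of $G$ with at most $c$ vertices in $B$. It contains $V(D)$ and induces a connected graph. A cycle that meets $D$ and leaves the ball has at least $c$ vertices of $B$ inside the ball.

Along a path, a vertex of $B$ leaves at most $\Delta K$ choices for the next vertex of $B$. Since $c$ is a constant, only $\pK$ edges leave a ball, each vertex lies in $\pK$ balls, and each ball meets $\pK$ other balls.

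A piece is \emph{$\tau$-good} if one of its listed linkages has weight at least $\tau$ and lies on a cycle of $G$ that leaves the ball of the piece. Proposition~\ref{prop:bht} lets us test this and find such a cycle.

\begin{lemma}\label{lem:heavy}
Given $m\ge1$ pieces that are $\tau$-good, with the cycles that witness this, one can find in polynomial time a function $\mu\colon E(G)\to[0,1]$ and a cycle $C^*$ of $G$ such that
\begin{itemize}
\item $\mu(D)\le1$ for each of the given pieces $D$, and $\mu$ is zero outside them;
\item $w(e)\ge\tau\mu(e)/\pK$ for every edge $e$;
\item $\mu(C^*)\ge m^{1-\gamma}/\pK$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{The initial family.} Greedily choose $m'\ge m/\pK$ of the pieces with disjoint balls. Each chosen piece $D$ contains a path $P_D$ of weight at least $\tau/K$ that lies on a cycle $C_D$ leaving the ball. The edges of $C_D$ inside the ball form a forest. Extend it to a spanning tree of the ball, and delete all other edges inside the ball. Doing this for all chosen pieces gives a graph $G'$. No edge of $P_D$ is a bridge of $G'$, because every deleted edge of $C_D$ lies in another ball and can be replaced by a tree path there.

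In the tree of $D$, mark the vertices incident with edges leaving the ball. Consider the minimal subtree containing them, and mark its branch vertices too. There are $\pK$ marks. A cycle of $G'$ uses no tree edge outside this subtree, so the subtree contains $P_D$. Hence $P_D$ has a subpath $J_D$ with no marked inner vertex and $w(J_D)\ge\tau/\pK$. Every cycle of $G'$ that uses an edge of $J_D$ uses all of $J_D$. Put $\mu(e)=w(e)/w(J_D)$ for $e\in J_D$, and $\mu(e)=0$ for all other edges. For the rest of the proof, weight means $\mu$.

A uniformly random element of the cycle space of $G'$ contains each non-bridge with probability $1/2$. By conditional expectations we find an even subgraph of weight at least $m'/2$. Give it an Eulerian orientation and send $2/\Delta$ units of flow along every arc. This circulation sends at most one unit through each vertex. By the integrality of maximum-weight circulations we find disjoint cycles in $G'$ of total weight at least $m'/\Delta$. Keep those of positive weight. Each of them has weight at least one and lies in no single chosen ball.

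\medskip
\textbf{Merging.} We now work in $G$, in phases $j=0,1,\dots$, and stop as soon as only one cycle remains. Put
\[
\theta=(3/2)^j,\qquad a_j=\min\{a,12(j+1)^2\},\qquad \kappa=12(\Delta+1)a_j^3\le K .
\]
During phase $j$ all cycles of the family have weight at least $\theta$. Each of them uses edges of at least $\theta$ paths $J_D$ and leaves their balls. For the initial cycles this was shown above, and every later cycle will have weight more than one. By~\eqref{eq:c}, each cycle therefore has more than $\kappa$ vertices in $B$.

Call a cycle \emph{light} if its weight is less than $3\theta/2$. Let $W$ be the current total weight. If the light cycles have total weight at most $W/a_j$, discard them and end the phase. Otherwise their number is $q>2W/(3a_j\theta)$, and we perform a \emph{switch} as follows.

Apply Proposition~\ref{prop:mader} with one member of $\mathcal S$ for each light cycle and one for the union of the other cycles. We obtain $\nu$ disjoint paths, called \emph{connectors}. There is a set $Y$ with $|Y|\le2\nu$ such that each component of $G-Y$ meets at most one member. For a light cycle $C$, consider the vertices of $Y$ that lie on $C$ or are adjacent to a component meeting $C$. They meet all paths from $C$ to the other cycles, so by~\ref{U} there are more than $\kappa$ of them. A vertex of $Y$ is counted for at most $\Delta+1$ light cycles. Therefore
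\[
\nu\ge\frac{q\kappa}{2(\Delta+1)}>\frac{4a_j^2W}{\theta}.
\]

View each cycle $C$ of the family as a circle on which an edge $e$ has length $\mu(e)$. Place $\lfloor\mu(C)/\theta\rfloor$ equally spaced arcs of length $\theta/a_j$ on it, and rotate them uniformly at random, independently for different cycles. Call these arcs \emph{sites}. There are at most $W/\theta$ sites, and a light cycle has exactly one. Each vertex of a cycle lies in a site with probability at least $1/(2a_j)$. So the expected number of connectors with both ends in sites exceeds $W/\theta$, and conditional expectations give rotations that achieve this. The multigraph formed by the sites and these connectors then contains a cycle, say with $\ell\ge2$ sites.

Add its $\ell$ connectors to the family. In each of its sites, delete the subpath between the two connector ends. The result is again a family of disjoint cycles. Each new cycle alternates between connectors and stretches of old cycles, and every stretch has weight at least $\theta(1-1/a_j)$. A connector joins different old cycles, so each new cycle has at least two stretches. Hence no new cycle is light.

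Every connector has an end on a light cycle, so the switch removes at least $\ell/2$ light cycles. It loses weight at most $\ell\theta/a_j$, which is at most $2\theta/a_j$ for each light cycle removed. Including the final discarding, phase $j$ retains at least a fraction $1-3/a_j$ of the weight.

Since $\theta\le m$, there are at most $1+\log_{3/2}m$ phases. The fraction of the initial weight that remains on the last cycle is at least
\[
(1-3/a)^{1+\log_{3/2}m}\prod_{j\ge0}\Big(1-\frac1{4(j+1)^2}\Big)=\Omega(m^{-\gamma}).\qedhere
\]
\end{proof}

\subsection{Instances and lobes}

The cycle $C^*$ need not lie in $X$, and it need not respect the pattern. We repair this in the following setting.

\begin{definition}
An \emph{instance} is a triple $(H,F,\Sigma)$. Here $H$ is a subgraph of $G$, and $F$ is a set of $p$ disjoint virtual edges on $V(H)$ with $1\le p\le K$. The set $\Sigma\subseteq V(G)$ has at most $5K$ vertices, and every edge of $G$ that is not in $H$ but has an end in $V(H)$ has an end in $\Sigma$. A \emph{solution} is a cycle of $H+F$ that contains $F$. A \emph{lobe} is a set $U\subseteq V(H)\setminus V(F)$ with $|N_H(U)|\le p$.
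\end{definition}

Put $b=5K(\Delta+1)$ and $s=2K(b+1)$. Call $U\subseteq V(H)$ \emph{rich} if $|U\cap B|>K$, and let $\Sigma_U=\Sigma\cap N_G[U]$. The set $N_H(U)\cup\Sigma_U$ meets every path of $G$ that starts in $U$ and leaves it. Thus, by~\ref{U} and the degree bound, any $\ell\ge2$ disjoint rich sets $U_1,\dots,U_\ell$ satisfy
\begin{equation}\label{eq:rich}
|N_H(U_i)|+|\Sigma_{U_i}|>K\ \text{ for all }i,\qquad\text{and}\qquad\sum_i|\Sigma_{U_i}|\le b .
\end{equation}

\begin{lemma}\label{lem:lobes}
In time $4^Kn^{\Oh(1)}$ one can find at most $b/(K+1-p)$ disjoint lobes such that every lobe inducing a connected subgraph of $H$ has at most $s$ vertices of $B$ outside their union.
\end{lemma}

\begin{proof}
We maintain a family of disjoint rich lobes, initially empty. By~\eqref{eq:rich} it always has at most $b/(K+1-p)\le b$ members. Suppose that some connected lobe has more than $s$ uncovered vertices of $B$. Then we can find a lobe $U$ with this many uncovered vertices: add a vertex $z$ adjacent to $V(F)$, and apply Proposition~\ref{prop:imp} for every $v\notin V(F)$.

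Go through the current members $U'$ one by one. Counting the contribution of each vertex gives
\[
\big|N_H(U\setminus N_H[U'])\big|+\big|N_H(U'\setminus N_H[U])\big|\le|N_H(U)|+|N_H(U')|\le2p .
\]
So one of the two differences is a lobe. Replace $U$ by the first difference or $U'$ by the second, accordingly. This makes the two sets disjoint and removes at most $p$ vertices from their union. Finally add $U$ to the family and drop all members that are not rich. These steps uncover at most $bK+(b+1)K\le s$ vertices of $B$. Hence the number of covered vertices of $B$ grows, and the process ends after at most $n$ rounds.
\end{proof}

We call the lobes produced by Lemma~\ref{lem:lobes} the \emph{selected} lobes.

\subsection{Absorbing a heavy path}

Fix an instance. A piece is \emph{free} if it is a subgraph of $H$ and has no vertex in a selected lobe. In this subsection weight refers to a function $\mu\geq 0$ that is zero outside the free pieces and has total at most one on each of them. Put $\omega=\Delta K(s+1)+1$. A connected subgraph of $H$ of weight at least $\omega$ has edges in at least $\omega$ free pieces, and so it contains a vertex of $B$ from each of them. This gives the following fact.
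\begin{enumerate}[label=(R)]
\item\label{R} Every connected subgraph of $H$ of weight at least $\omega$ has more than $K(s+1)$ vertices of $B$ outside the selected lobes. In particular, its vertex set is rich.
\end{enumerate}

Suppose that two disjoint paths are joined by disjoint paths, the \emph{rungs}, whose ends appear in the same order on both. The \emph{zigzag} runs along the first path, crosses the first rung, runs along the second path, crosses the second rung, and so on. It contains all the rungs. If their number is even, it ends on the path where it started.

Put $h=2p+5$ and $N=12(\Delta h+b)$. A \emph{chain of weight $x$} consists of disjoint connected vertex sets $W_1,\dots,W_N$ of $H$, called \emph{windows}, and a path $R$ inside $W=\bigcup_iW_i$. The path visits the windows in this order and meets each $W_i$ in a subpath $R_i$ of weight at least $x$.

\begin{lemma}\label{lem:chain}
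Given a chain of weight $x\ge\omega$ and a set $Y\subseteq V(H)\setminus W$, one can find in polynomial time either
\begin{itemize}
\item a cycle in $H-Y$ of weight at least $x/12$, or
\item $h$ disjoint $W$--$Y$ paths in $H$, none starting in $W_1\cup W_N$ and no two starting in the same window or in consecutive windows.
\end{itemize}
\end{lemma}

\begin{proof}
For $1<i<N$ let $W_{<i}$ and $W_{>i}$ be the unions of the windows before and after $W_i$. Both sets are connected.

\medskip
\textbf{Case 1.} \emph{For some $i$, the graph $H-Y$ has three disjoint $W_{<i}$--$W_{>i}$ paths.} Contract the two sets to vertices $y$ and $y'$. We get internally disjoint $y$--$y'$ paths $P_1,P_2,P_3$, and $R_i$ extends to a $y$--$y'$ path $\bar R$. A \emph{chord} is a nontrivial subpath of $\bar R$ that has its ends, but no inner vertex and no edge, in $P_1\cup P_2\cup P_3$.

If a chord has both ends on one $P_j$, use it in place of the subpath between its ends. If two disjoint chords join the same two paths and their ends appear in opposite orders, use them in place of the two subpaths between their ends. Either move preserves three internally disjoint $y$--$y'$ paths. The added and the deleted paths together form a cycle, so some deleted edge is not in $\bar R$. Since only edges of $\bar R$ are added, the process stops after polynomially many moves.

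At the end, one of the three paths has weight at least $x/6$, or the chords between some two of them, say $P_1$ and $P_2$, have weight at least $x/6$. In the first case take the cycle formed by that path and another one. In the second case, taking every second such chord along $\bar R$ gives disjoint chords of weight at least $x/12$. They are rungs between $P_1$ and $P_2$, and their zigzag forms a cycle with $P_3$. As the contracted sets are connected, the cycle lifts to $H-Y$.

\medskip
\textbf{Case 2.} \emph{For every $i$, a set $Z_i$ of at most two vertices meets all $W_{<i}$--$W_{>i}$ paths of $H-Y$.} By Menger's theorem this is the only other case. Let $Z=\bigcup_iZ_i$, so $|Z|\le2N$. A component of $H-Y-Z$ cannot meet two windows whose indices differ by more than one. For $i\equiv3\pmod 6$ let $U_i$ be the union of $W_i$ and all components of $H-Y-Z$ that meet $W_i$. These $N/6$ sets are disjoint and connected, and they are rich by~\ref{R}. The set $U_i$ meets no window other than $W_{i-1},W_i,W_{i+1}$.

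Every edge of $H-Y$ that leaves some $U_i$ has an end in $Z$. There are at most $2N\Delta$ such edges, and each leaves at most two of the sets. So at least $N/12=\Delta h+b$ of the sets have at most $48\Delta\le K$ neighbors in $H-Y$. By~\eqref{eq:rich}, at least $\Delta h$ of those have $\Sigma_{U_i}=\emptyset$, and each of these must have a neighbor in $Y$. By the degree bound, $h$ of them can be matched to distinct neighbors in $Y$. For each of these take a $W$--$Y$ path that ends at the matched neighbor and otherwise lies in $U_i$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Given a solution $Q$ of the instance and a path in $H$ of weight $M$, one can find in polynomial time a solution of weight at least $M/\pK-1$.
\end{lemma}

\begin{proof}
We may assume that $M$ exceeds a sufficiently large fixed power of $K$, since otherwise $Q$ will do. We treat four situations. Each is either solved directly or reduced to an earlier one at the cost of a factor $\pK$. So we may assume that all paths, cycles and chains below have weight at least $\omega$.

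\medskip
\textbf{Step 1.} \emph{A cycle $T$ of $H$ disjoint from $Q$.} Suppose that a set $Z$ of at most $p$ vertices meets all $T$--$Q$ paths of $H$. At most $p$ components of $H-Z$ meet $T$. They avoid $V(Q)\supseteq V(F)$, so they are connected lobes. By Lemma~\ref{lem:lobes}, $T$ has at most $ps+p$ vertices of $B$ outside the selected lobes. This contradicts~\ref{R}.

Hence there are $p+1$ disjoint $T$--$Q$ paths, and two of them end on the same segment. Reroute that segment through these two paths and the heavier arc of $T$. The new solution has weight at least $\mu(T)/2$.

\medskip
\textbf{Step 2.} \emph{A path $R$ of $H$ disjoint from $Q$.} Edges have weight at most one, so cutting $R$ greedily gives a chain of weight $x=\mu(R)/N-2$ whose windows are subpaths. Apply Lemma~\ref{lem:chain} with $Y=V(Q)$. If it returns a cycle, use Step~1. Otherwise two of the $h>p$ paths end on the same segment. Reroute that segment through them and the part of $R$ between their starting points. This part contains a whole window.

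\medskip
The last two steps use \emph{straightening}. Let $R$ be a path or a cycle of $H$. A \emph{chord} is now a nontrivial subpath of $R$ that has its ends, but no inner vertex and no edge, in $Q$. Orient $Q$, and apply the following moves.
\begin{itemize}
\item If a chord has both ends on one segment, use it in place of the subpath between its ends.
\item Suppose that two disjoint chords join $u$ to $u'$ and $v$ to $v'$, where $u$ precedes $v$ on one segment and $u'$ precedes $v'$ on another. Use them in place of the subpaths from $u$ to $v$ and from $u'$ to $v'$.
\end{itemize}
Both moves give a solution. We stop when no move applies, or when $R$ is a cycle with at most two chords. In each move the added and deleted paths form a cycle that is not contained in $R$. So $|E(Q)\setminus E(R)|$ decreases, and the process ends. If no move applies, then the chords between any two segments can be ordered so that their ends advance weakly along one segment and retreat weakly along the other.

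\medskip
\textbf{Step 3.} \emph{A cycle $T$ of $H$ that meets at most two segments of $Q$.} Straighten $Q$ along $T$. The cycle still meets at most two segments $S$ and $S'$. We claim that it now has at most two chords.

Otherwise no move applies. Order the chords as above, and let $y,y'$ be the ends of a chord that is neither first nor last. No other chord has the same two ends. The rest of $T$ is a $y$--$y'$ path that contains both the first and the last chord. But $\{y,y'\}$ separates these two chords in $S\cup S'\cup T$, a contradiction.

So either $\mu(Q)\ge\mu(T)/3$, or $T$ contains a path that is disjoint from $Q$ and has weight at least $\mu(T)/3-2$. In the second case use Step~2.

\medskip
\textbf{Step 4.} \emph{An arbitrary path $R$ of weight $M$.} By Step~2 we may assume that $R$ meets $Q$. Straighten $Q$ along $R$. The path consists of edges of $Q$, chords, and two end parts. We are done if $\mu(Q)\ge M/4$, and Step~2 applies if an end part has weight at least $M/4$. Otherwise the chords between some two segments have weight at least $M/(2p^2)$. Taking every second one along $R$ gives disjoint chords of weight at least $M/(4p^2)$. They are rungs between the two segments. Let $A$ and $A'$ be the subpaths of these segments from the first rung to the last.

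Put $x=M/(8p^2N)$. If some rung has weight at least $x/3$, apply Step~2 to its interior. Otherwise divide the rungs into $N$ consecutive groups of weight at least $x$. Each group has at least three rungs. Let $W_i$ consist of the rungs of the $i$th group and the vertices of $A$ and $A'$ from its first rung up to, but not including, the next group. With the zigzag, these windows form a chain of weight $x$. Apply Lemma~\ref{lem:chain} with $Y=V(Q)\setminus V(A\cup A')$. A cycle in $H-Y$ meets at most two segments, and Step~3 handles it.

So suppose that we obtain $h=2(p+2)+1$ paths. If one starts inside a rung, extend it along that rung to $A$. The set $Y$ is the union of at most $p+2$ subpaths of segments. Hence two of the paths end on the same such subpath $S''$ and start on the same side, say at $u_1,u_2\in V(A)$. Add these two paths to $Q$. Delete the part of $A$ between $u_1$ and $u_2$, and the part of $S''$ between their other ends. The result contains $F$ and consists of one or two cycles.

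If there are two cycles, then $u_1$ and $u_2$ lie on different ones, and so do $A\cap W_1$ and $A\cap W_N$. The whole of $A'$ lies on one cycle. Thus the rungs of $W_1$, or those of $W_N$, join the two cycles. Add two such rungs and delete the parts of $A$ and $A'$ between their ends. This merges the cycles.

We now have a solution. Some window lies strictly between those of $u_1$ and $u_2$. Its part of $A'$ belongs to the solution, and its other vertices do not. Reroute this part of $A'$ as a zigzag through the rungs of the window, omitting one rung if their number is odd. The new solution has weight at least $2x/3$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:bag}}

It suffices to treat the values of $\tau$ that are weights of listed linkages. For each of them we generate candidate solutions of $\pi=(F,I)$, and we return the heaviest candidate. An arbitrary solution of $\pi$ is a candidate. If $F=\emptyset$, so is every listed linkage that is a cycle. Hence we may assume that $C$ is not itself a listed linkage.

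\subparagraph{The instances.}
We have $|\partial X|\le2K$, so $|F|\le K$. If $F\ne\emptyset$, the only \emph{root instance} is $(X-I,F,\partial X)$. If $F=\emptyset$, there is one root instance for each edge $e\in X$: we make $e$ virtual and let $\Sigma$ consist of $\partial X$ and the ends of $e$.

Let $(H,F_0,\Sigma)$ be an instance with $p$ virtual edges. For each selected lobe $U$, let $H_U$ be the set of edges of $H$ with an end in $U$. For every pattern $(F',I')$ on the vertices of $N_H(U)$ with $F'\neq\emptyset$, create the \emph{child}
\[
\big(H_U-I',\ F',\ \Sigma\cup N_H(U)\big).
\]
A child has at most $p/2$ virtual edges. So the recursion has depth at most $\log K$, the size of $\Sigma$ never exceeds $2K+2+2K\le5K$, and every child is an instance. Each root has $2^{\Oh(K\log K)}$ descendants.

The cycle $C$ \emph{induces} some of these instances. It gives a solution of a root instance; if $F=\emptyset$, fix the root of any one edge of $C$. If the solution of an induced instance has an edge in $H_U$, then its pattern on $H_U$ determines an induced child and a solution of that child. By repeated substitution, the linkage of \emph{any} solution of an induced instance can be completed to a solution of $\pi$.

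By Lemma~\ref{lem:lobes}, a root has at most $b$ selected lobes. Every other instance has $p\le K/2$, and therefore at most $2b/K=10(\Delta+1)$ selected lobes. So $C$ induces only $\pK$ instances.

Call a piece \emph{exceptional} in an instance if its ball meets $\Sigma$, or meets $N_H(U)$ for a selected lobe $U$. Each instance has $\pK$ exceptional pieces.

\begin{claim}\label{cl:cover}
Every $D\in\mathcal A$ is exceptional in some induced instance, or it is $\tau$-good and free in some induced instance.
\end{claim}

\begin{proof}
Suppose that $D$ is never exceptional. At the induced root its ball avoids $\Sigma$, so $D\subseteq H$. The cycle $C$ passes through the ends of the virtual edges, which lie in $\Sigma$. Hence $C$ leaves the ball, and $D$ is $\tau$-good. If $D$ meets a selected lobe $U$, then $V(D)\subseteq U$, because $D$ is connected and avoids $N_H(U)$. As $C$ has an edge in $D$, there is an induced child for $U$, and its graph contains $D$. Continuing in this way, we reach an induced instance in which $D$ is free.
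\end{proof}

\subparagraph{Candidates from rounding.}
Consider an instance that has a solution, and let $m$ be the number of its free $\tau$-good pieces. If $m\geq1$, apply Lemma~\ref{lem:heavy} to them. Delete from $C^*$ the vertices of $\Sigma$, or one edge if $C^*$ avoids $\Sigma$. This loses $\mu$-weight at most $10K$ and leaves at most $5K$ paths. By the definition of an instance, each of these paths that has an edge in $H$ lies entirely in $H$. Apply Lemma~\ref{lem:absorb} to the heaviest one, and complete the resulting linkage to a solution of $\pi$ if this is possible. For an induced instance we obtain a candidate whose $w$-weight is at least
\begin{equation}\label{eq:gain}
\tau\big(m^{1-\gamma}/\pK-1\big).
\end{equation}

\subparagraph{Candidates from enumeration.}
Choose $m_0=k^2\pK$ so that \eqref{eq:gain} is at least $2k\tau$ for all $m\ge m_0$. For each root form a set of pieces. It contains the exceptional pieces of all instances in the recursion tree of the root, and the free $\tau$-good pieces of those instances that have fewer than $m_0$ of them. This set has $2^{\Oh(K\log K)}$ members, since $\log k\le K$. For every choice of at most $k$ members and of one listed linkage in each, try to complete the union to a solution of $\pi$. We do this when the union consists of disjoint paths, of which there are at most $kK$. If it is a cycle, we check it directly. The time is within the stated bound.

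\subparagraph{The guarantees.}
If some induced instance has at least $m_0$ free $\tau$-good pieces, then $w(Q)\ge2k\tau$. Otherwise Claim~\ref{cl:cover} shows that the enumeration tries the linkages $C\cap D$ for $D\in\mathcal A'$, and $C$ shows that they can be completed. This proves~(ii).

In particular, $w(Q)\ge\tau$ if $\mathcal A\ne\emptyset$. This proves (i) when $|\mathcal A|$ is at most a fixed power of $K$. For larger $\mathcal A$, Claim~\ref{cl:cover} gives an induced instance with $m\ge|\mathcal A|/\pK$, and (i) follows from~\eqref{eq:gain}.\qed

\section{Approximation for cycles}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:main}}

We treat each connected component separately and process the nodes of the decomposition from the leaves up. For every node $t$ and every pattern $\pi$ on $G_t$ that has a solution, we store a linkage $\sol(t,\pi)$. The list of a piece $G_u$ consists of the linkages stored at $u$. The list of a single edge consists of that edge. We let $\sol(t,\pi)$ be the heaviest linkage of a solution of $\pi$ among the following edge sets:
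\begin{itemize}
\item the linkage given by Lemma~\ref{lem:bag} for $X=G_t$ and $\pi$;
\item for each child $u$ of $t$, every linkage stored at $u$, either alone or together with the linkage given by Lemma~\ref{lem:bag} for $X=G_t\setminus G_u$ and some pattern.
\end{itemize}
The output is the cycle stored at the root. Since $K=\Oh(\log^3k)$, the running time is $2^{\Oh(k^2)}$ times a polynomial.

The first claim says that a few partial solutions are carried up the tree without loss.

\begin{claim}\label{cl:lift}
Let $C$ be a cycle with pattern $\pi$ on $G_t$. Let $D_1,\dots,D_r$, where $1\le r\le k$, be edge-disjoint pieces at nodes of the subtree of $t$. Suppose that each $C\cap D_i$ is a listed linkage of weight at least $\tau>0$. Then
\[
w(\sol(t,\pi))\ge\min\Big\{2k\tau,\ \sum_iw(C\cap D_i)\Big\}.
\]
\end{claim}

\begin{proof}
Use induction on the height of $t$. Go through the children $u$ of $t$ such that some $D_i$ is a piece at a node of the subtree of $u$. For each of them, substitute the linkage stored for the pattern of the current cycle on $G_u$. By induction its weight is at least the minimum of $2k\tau$ and the corresponding part of the sum. Now apply Lemma~\ref{lem:bag}(ii) to these pieces $G_u$ and to those $D_i$ that are pieces at $t$.
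\end{proof}

\begin{claim}\label{cl:main}
There is $\beta=\pK$ such that the following holds for every integer $j\ge-1$. If a cycle $C$ has pattern $\pi$ on $G_t$ and $0<w(C\cap G_t)\le k^j$, then
\[
w(C\cap G_t)\le\beta^{j+1}\,w(\sol(t,\pi))^{1+\varepsilon}.
\]
\end{claim}

\begin{proof}
We use induction on $j$. The case $j=-1$ is vacuous, since weights are integers. Let $W=w(C\cap G_t)$. All substitutions below take place inside $G_t$, so they do not change $\pi$.

Call a node $x$ of the subtree of $t$ \emph{big} if $w(C\cap G_x)>W/k$. A piece at a big node is \emph{small} if $C$ has positive weight in it and it is either a single edge or $G_u$ for a node $u$ that is not big. The small pieces are edge-disjoint and carry all of the weight $W$. Substitute stored linkages into the small pieces $G_u$, one at a time. Let $v_D$ be the weight that the resulting cycle has in a small piece $D$. The induction hypothesis and the integrality of weights give $w(C\cap D)\le\beta^jv_D^{1+\varepsilon}$. Let $\Phi_x$ be the sum of $v_D^{1+\varepsilon}$ over the small pieces at $x$. Then $W\le\beta^j\sum_x\Phi_x$.

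Put a big node $x$ into class $i$ if $W/2^{i+1}<w(C\cap G_x)\le W/2^i$. There are at most $1+\log k$ classes. Choose a class $\mathcal X$ with
\begin{equation}\label{eq:class}
W\le\beta^j(1+\log k)\sum_{x\in\mathcal X}\Phi_x .
\end{equation}
A node has at most one child in its own class, and the weights $w(C\cap G_x)$ do not increase down the tree. Hence $\mathcal X$ consists of downward paths whose top nodes have disjoint subtrees. There are at most $k$ such paths.

Process each path from the bottom. At a node $x$, let $X=G_x\setminus G_u$ if $u$ is the child of $x$ on the path, and let $X=G_x$ if $x$ is the lowest node. If the current cycle has an edge in $X$, substitute the linkage given by Lemma~\ref{lem:bag}, and let $V_x$ be its weight. Otherwise put $V_x=0$. Let $v_1\ge v_2\ge\cdots$ be the values $v_D$ of the small pieces at $x$. These pieces lie in $X$, and they still carried their listed linkages before this substitution. So Lemma~\ref{lem:bag}(i) with $\tau=v_i$ gives $v_i\le\pK V_x/i^{1-\gamma}$. As $(1-\gamma)(1+\varepsilon)\ge1+\varepsilon/2$ and $1/\varepsilon\le K$,
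\begin{equation}\label{eq:phi}
\Phi_x\le\pK\,V_x^{1+\varepsilon}\sum_{i\ge1}i^{-1-\varepsilon/2}\le\pK\,V_x^{1+\varepsilon}.
\end{equation}
The part of the current cycle in $G_x$ is now one of the edge sets that the algorithm considered at $x$. So substituting the linkage stored at $x$ does not decrease its weight. Do this, and move up the path.

Let $V=\sum_{x\in\mathcal X}V_x$. At the end, the cycle uses stored linkages of total weight at least $V$ at the top nodes. If $t$ is a top node, then $w(\sol(t,\pi))\ge V$. Otherwise ignore the top nodes whose linkage has weight less than $V/(2k)$, and apply Claim~\ref{cl:lift} to the others with $\tau=V/(2k)$. This gives $w(\sol(t,\pi))\ge V/2$. Since $\sum_xV_x^{1+\varepsilon}\le V^{1+\varepsilon}$, inequalities \eqref{eq:class} and \eqref{eq:phi} yield
\[
W\le\beta^j\,\pK\,w(\sol(t,\pi))^{1+\varepsilon}.
\]
The factor $\pK$ here depends on neither $j$ nor $\beta$, and we take it as $\beta$.
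\end{proof}

Let $C$ be a heaviest cycle. If $L\le k$, apply Claim~\ref{cl:lift} at the root, with $\tau=1$, to the edges of $C$ that have positive weight. It shows that the output is optimal. If $L>k$, apply Claim~\ref{cl:main} at the root with $j=\lceil\log L/\log k\rceil$. We have $j+1\le3\log L/\log k$ and $\log\beta=\Oh(\log\log k)$. So the output has weight at least
\[
\frac{L}{L^{\varepsilon}\beta^{j+1}}\ge L^{1-\Oh(\log\log k/\log k)}.
\]
Running the algorithm with $\lceil\sqrt k\,\rceil$ in place of $k$ gives the stated running time and changes only the hidden constant.\qed

\subsection{Proof of Corollary~\ref{cor:main}}

For cycles, use unit weights and take $k=\max\{16,\lceil\log n\rceil\}$ or $k=\max\{16,\lceil n^\delta\rceil\}$.

For $(s,t)$-paths, add a vertex $z$ joined to $s$ and $t$ by edges of weight zero, and apply Theorem~\ref{thm:main} to the block containing $z$. If the cycle found passes through $z$, delete $z$. Otherwise join $s$ and $t$ to the cycle by two disjoint paths and take the heavier arc, as in~\cite{FGSS}. This loses a factor of at most two. For \textsc{Longest Path}, try all pairs $s,t$.

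For \textsc{Longest Circuit} we build a graph of maximum degree three. It has a vertex $(v,e,f)$ for every vertex $v$ of the input and all edges $e,f$ incident with $v$. For fixed $v$ and $e$, join these vertices into a path that starts at $(v,e,e)$. For $e\ne f$, join $(v,e,f)$ to $(v,f,e)$. All these edges have weight zero. For each input edge $e=uv$, join $(u,e,e)$ to $(v,e,e)$ by an edge of weight one. A cycle of positive weight $\ell$ projects to a closed trail of length $\ell$. Conversely, a closed trail lifts to a cycle: when it passes from $e$ to $f$ at $v$, use the paths of $(v,e)$ and $(v,f)$ and the edge between them. Now apply Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Bazgan, Santha, and Tuza~\cite{BST} proved that approximating \textsc{Longest Path} within any constant factor is NP-hard in cubic Hamiltonian graphs. So our assumption gives $\delta_1>0$ such that no randomized algorithm finds a path of length $N/3$ in every $N$-vertex cubic Hamiltonian graph in time $2^{\Oh(N^{\delta_1})}$. Put $\eta=\delta_1/4$.

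Given such a graph, guess an edge of a Hamiltonian cycle. Delete it, and attach pendant vertices $s$ and $t$ to its two ends. Call the result $H_1$. Obtain $H_d$ from $H_1$ by replacing every edge with a copy of $H_{d-1}$, whose two pendant vertices are identified with the ends of the edge. Then $H_d$ has maximum degree three, at most $(2N)^d$ edges, and an $(s,t)$-path of length at least $N^d$. For the cycle problem, add the edge $st$. Pad with isolated vertices so that $n=N^{2d}$.

A path in $H_d$ consists of complete traversals of copies of $H_{d-1}$, which follow a path of $H_1$, and of at most two end parts inside single copies. Suppose that it has length at least $\lambda^d$. Then either the path of $H_1$ has length at least $\lambda-2$, or one of the parts has length at least $\lambda^{d-1}$. By induction we can extract a path of length at least $\lambda-2$ in $H_1$. An approximation within $2^d$ allows $\lambda=N/2-1$. For large $N$ it therefore yields a path of length at least $N/3$ in the cubic graph.

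For (a), take $d=\lceil N^{\delta_1/2}\rceil$. Then $n^{\Oh(1)}\le2^{\Oh(N^{\delta_1})}$ and $\log\log n\ge(\delta_1/2)\log N$, so $n^{\eta/\log\log n}\le2^d$. For (b), take $d=\lfloor\delta_1/(2\delta)\rfloor$. Then $n^\delta\le N^{\delta_1}$ and $2^{\eta/\delta}\le2^d$. In both cases the assumed algorithm contradicts the choice of $\delta_1$.\qed

\section{Conclusion}\label{sec:concl}

Under a weak complexity assumption, the best polynomial-time ratio for long paths and cycles in graphs of bounded degree, and for long circuits in all graphs, is $n^{(\log\log n)^{-1+o(1)}}$. A polylogarithmic ratio is possible in subexponential time.

The main open question is whether Theorem~\ref{thm:main} holds without the degree bound. A few vertices of high degree can make a bag unbreakable, although a cycle can use each of them only once. The counting in Lemma~\ref{lem:heavy} then fails. By~\cite{FGSS}, a positive answer would give a cycle of length $2\delta(G)+r^{1-o(1)}$ in every $2$-connected graph with minimum degree $\delta(G)$ and a cycle of length $2\delta(G)+r$.

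Two other questions remain. Can the factor $\log\log k$ be removed from Theorem~\ref{thm:main}? This would match both parts of Theorem~\ref{thm:lower} and give a constant ratio in time $2^{\Oh(n^\delta)}$. Can the algorithm be derandomized? A deterministic version of Proposition~\ref{prop:bht} with running time $2^{r^{\Oh(1)}}n^{\Oh(1)}$ would suffice.

\end{document}
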